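\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\len}{\mathrm{len}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{remark}[lemma]{Remark}

\title{Spatial Matching in Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A platform holds $n$ supply units at known points of $\bR^d$. An adversary fixes $n$ demand units, which arrive in uniformly random order. Each must be matched on arrival, at a cost equal to the distance between the pair. For i.i.d.\ demand a constant competitive ratio is possible in every metric space. For random order the best known ratio has been $O(\log n)$, even on the line, where no lower bound growing with $n$ was known. We show that the optimal ratio is $\Theta(\sqrt{\log n})$ on the line and in every fixed dimension. The lower bound comes from a dyadic hierarchy of urns with a unit of slack at each node, which generates exchangeable demand that is nearly evenly spread and yet unpredictable at every length scale. The upper bound, $O(\sqrt{d\log n})$, is attained by a greedy algorithm that periodically realigns itself with an offline optimum for a randomly tilted cost.

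\medskip
\noindent\textbf{Keywords:} online matching, random order, competitive ratio, exchangeability, length scales.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A platform that hands out rooms, parking spots or equipment must commit to each customer before meeting the next. When customers and goods are described by a few numerical attributes, both are points of $\bR^d$, and the distance between a matched pair measures how poor the match is. This paper asks how much the platform loses by deciding online when the customers, whoever they are, arrive in random order.

The standard formulation is online metric matching \cite{KP93,KMV94}. There are $n$ \emph{supply} units at known locations, and $n$ \emph{demand} units arrive one at a time. Each demand unit is matched at once, and for good, to an unused supply unit. The \emph{competitive ratio} compares the expected total distance with that of the best matching in hindsight. What is known depends on how demand arrives.
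\begin{itemize}
\item If demand is i.i.d., a constant ratio is achievable in every metric space. This was shown recently, first for a known distribution and then for an unknown one \cite{FMV26,FK26,Har26}, following \cite{GGPW19}.
\item If an adversary chooses the locations but the order is uniformly random, the optimal ratio over general metric spaces is $\Theta(\log n)$ \cite{Rag16}. The lower bound does not apply to the line. To our knowledge, in fixed dimension there was neither a sublogarithmic upper bound nor a lower bound growing with $n$.
\item If the adversary also chooses the order, a ratio of $O(\log n)$ is achievable on the line \cite{GL12,Rag18}, and a constant ratio is not.
\begin{fact}[Adversarial order on the line \cite{PS23}]
\label{fact:PS}
For $n=2^i-1$, every randomized algorithm has competitive ratio $\Omega(\sqrt{\log n})$ on the line. The instance has $\log_2(n+1)$ rounds, and the bound holds even if each round is revealed all at once.
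\end{fact}
\end{itemize}
The proof of Fact~\ref{fact:PS} depends on its schedule, in which the rounds go from short length scales to long ones. A random shuffle destroys this schedule. One could therefore hope that on the line random order is as easy as i.i.d.\ demand. We show that it is not, and we find the optimal ratio.

We work with two models:
\begin{itemize}
\item A \emph{batched} model, in which adversarial demand arrives in $J$ batches. It serves as a benchmark and as a tool.
\item The \emph{random-order} model, which is our main subject.
\end{itemize}

\smallskip
{\bf Summary of contributions.}
Our main result is that the optimal competitive ratio in the random-order model is $\Theta(\sqrt{\log n})$ in every fixed dimension $d\ge1$. The lower bound holds for randomized algorithms, with the supply at the points $1,\dots,n$ of a line. It strengthens Fact~\ref{fact:PS} by removing the adversary's control of the order, and it separates random order from i.i.d.\ demand on the line.

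We also locate the difficulty in time. If the last $K\le n/2$ matches are not charged, the optimal ratio is $\Theta\big(\sqrt{\log(4n/(K+1))}\big)$. In particular, the first $(1-\epsilon)n$ arrivals can be served with ratio $O(\sqrt{\log(1/\epsilon)})$ in fixed dimension. One algorithm, which we call \emph{Tilted Greedy}, is optimal for all $K$.

The lower bound construction echoes a feature of Kanoria's Hierarchical Greedy algorithm \cite{Kan25}. That algorithm routes units down a dyadic tree according to current counts, and leaves an additive slack between the target of a node and the targets of its children. The slack lets each length scale be treated separately. We use a tree with slack for the opposite purpose, to generate demand. Each length scale then costs an online algorithm the same amount, while offline the scales partly cancel.

For the upper bound, we show that $J$ adversarial batches can be served with ratio $O(\sqrt{dJ})$. We then show that a random order behaves like about $\log_2 n$ batches, one for each halving of the number of arrivals still to come.

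\smallskip
{\bf Organization of the paper.}
Sections~\ref{sec:batched} and~\ref{sec:random} define the two models and state our results. Section~\ref{sec:analysis} gives the algorithm and proves the upper bounds. Section~\ref{sec:discussion} discusses related work and open directions. The appendix proves the lower bound.

\section{Batched model}
\label{sec:batched}

We first consider demand that comes in a few large groups. Throughout, $|\cdot|$ is the Euclidean norm (or the cardinality of a set), and $\len(\mu)$ is the total length of the edges of a matching $\mu$. Distinct units may share a location.

\smallskip
{\bf Model.}
A set $S$ of $n$ supply units in $\bR^d$ is given. An adversary fixes in advance disjoint sets $A_1,A_2,\dots$ of demand units, possibly empty, with at most $n$ units in total. In period $j$ the batch $A_j$ is revealed, and its units must be matched to distinct unused supply units. We write $\OPT$ for the least length of a matching that covers all the demand.

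\begin{theorem}[Achievability with batches]
\label{thm:batch}
There is a randomized algorithm such that, for every instance and every $J\ge1$, the expected total cost of the first $J$ batches is at most $8\sqrt{2\pi dJ}\cdot\OPT$.
\end{theorem}

The standard analysis of the Permutation algorithm of \cite{KP93,KMV94} gives the factor $2J-1$. The algorithm in Theorem~\ref{thm:batch} is Permutation with a random linear term added to the cost. By Fact~\ref{fact:PS}, the dependence $\sqrt J$ cannot be improved, even for $d=1$.

\section{Random-order model}
\label{sec:random}

We now return to demand that arrives one unit at a time.

\smallskip
{\bf Model.}
A set $S$ of $n$ supply units in $\bR^d$ is given, and an adversary fixes a set $R$ of $n$ demand units. The algorithm knows $S$ but not $R$. The units of $R$ are put in uniformly random order, and in each period $t=1,\dots,n$:
\begin{itemize}
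\item the $t$-th demand unit is revealed;
\item the algorithm matches it to an unused supply unit and pays the distance between them.
\end{itemize}
As before, $\OPT$ is the least length of a perfect matching between $R$ and $S$. For an integer $0\le K\le n/2$, let $\rho_d(n,K)$ be the infimum of those $\rho$ for which some randomized algorithm guarantees
\[
\Ex[\text{cost of the first } n-K \text{ matches}]\le\rho\cdot\OPT\qquad\text{for all } S,R .
\]
Thus $\rho_d(n,0)$ is the usual optimal competitive ratio. Our bounds depend on $n$ and $K$ through
\[
\lambda\triangleq\log_2\frac{4n}{K+1}.
\]

\begin{theorem}[Lower bound]
\label{thm:lower}
For all $d\ge1$, $n\ge1$ and $0\le K\le n/2$, we have $\rho_d(n,K)\ge 2^{-21}\sqrt{\lambda}$.
\end{theorem}

We have not tried to optimize the constant. The hard instance is drawn from the following process, which we call the \emph{hierarchical urn}. It has a parameter $L=2^h\le n$, with $h\ge 1$. The main case is $L=n$.

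Put one supply unit at each of the points $1,\dots,n$ of a line. Let $b\triangleq\lfloor n/L\rfloor$, and cut $\{1,\dots,bL\}$ into $b$ \emph{blocks} of $L$ consecutive points. The blocks are the \emph{cells} of depth $0$. Each cell $I$ of depth $\ell<h$ is split into its left and right halves $I'$ and $I''$, which are cells of depth $\ell+1$. The cells of depth $h$ are single points. We fill urns with tickets as follows.
\begin{itemize}
\item The \emph{top urn} holds $L$ tickets naming each block, and one ticket naming each of the points $bL+1,\dots,n$. It holds $n$ tickets in all.
\item Each cell $I$ of depth less than $h$ has its own urn, holding $|I|/2+1$ tickets naming $I'$ and $|I|/2+1$ tickets naming $I''$.
\end{itemize}
To generate a demand unit, draw a ticket from the top urn. As long as the ticket names a cell with more than one point, draw the next ticket from the urn of that cell. Place the demand unit at the point named by the last ticket. All draws are uniform and without replacement. We generate $n$ demand units in this way.

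The extra ticket for each child is the slack. It is small enough that each depth adds only $O(1)$ to the variance of the gap between cumulative demand and cumulative supply, so $\Ex[\OPT]=O(n\sqrt h)$. It is also large enough to hide the future. When $k$ arrivals remain, the next one cannot be located to a precision much better than $n/k$. Summing $n/k$ over $k$ gives an online cost of order $nh$. Finally, drawing without replacement is exchangeable, so the demand is already in uniformly random order. The appendix proves these three statements.

The next theorem shows that the lower bound has the right order.

\begin{theorem}[Achievability]
\label{thm:upper}
On every instance in $\bR^d$, and for every $0\le K\le n/2$, the expected cost of the first $n-K$ matches of Tilted Greedy is at most $181\sqrt{d\lambda}\cdot\OPT$.
\end{theorem}

\begin{corollary}
For every fixed $d\ge1$, the optimal competitive ratio of online matching in $\bR^d$ in the random-order model is $\Theta(\sqrt{\log n})$.
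\end{corollary}

All norms on $\bR^d$ are equivalent, so the corollary holds for any of them.

\section{Matching algorithm and proofs of achievability results}
\label{sec:analysis}

Section~\ref{subsec:alg} defines the algorithm. Section~\ref{subsec:batch} proves Theorem~\ref{thm:batch}, and Section~\ref{subsec:random} deduces Theorem~\ref{thm:upper} from it.

\subsection{The Tilted Greedy algorithm}
\label{subsec:alg}

For $\theta\in\bR^d$, define the \emph{tilted cost} of matching a demand unit $r$ to a supply unit $s$ by
\[
c_\theta(r,s)\triangleq|s-r|+\theta\cdot(s-r),
\]
and let $c_\theta(\mu)$ be its sum over the edges of a matching $\mu$. Then
\begin{equation}
\label{eq:sandwich}
\tfrac12\len(\mu)\le c_\theta(\mu)\le\tfrac32\len(\mu)\qquad\text{if }|\theta|\le\tfrac12 .
\end{equation}
The algorithm draws its tilt $\theta$ once, from the Gaussian law $N(0,\sigma^2 \mathrm{Id})$ with $\sigma\triangleq1/(4\sqrt d)$, conditioned on $|\theta|\le1/2$.

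Given batches $A_1,A_2,\dots$, let $R_j\triangleq A_1\cup\dots\cup A_j$. Call a matching \emph{$\theta$-optimal for $R_j$} if it minimizes $c_\theta$ among the matchings whose set of matched demand units is $R_j$. The following lemma is the classical fact behind Permutation \cite{KP93,KMV94}. We write $\oplus$ for the symmetric difference of edge sets.

\begin{lemma}[Optimal matchings can be nested]
\label{lem:nested}
Let $|\theta|\le1/2$, and let $\mu_{j-1}$ be $\theta$-optimal for $R_{j-1}$. There are vertex-disjoint augmenting paths $(P_r)_{r\in A_j}$ for $\mu_{j-1}$, with $P_r$ leading from $r$ to a supply unit $s(r)$ unmatched in $\mu_{j-1}$, such that
\[
\mu_j\triangleq\mu_{j-1}\oplus\bigcup_{r\in A_j}P_r
\]
is $\theta$-optimal for $R_j$. Moreover, $c_\theta(\mu_j)\le\frac32\OPT$ and $\len(\mu_j)\le3\,\OPT$.
\end{lemma}

\begin{proof}
Let $\mu'$ be any $\theta$-optimal matching for $R_j$. In $\mu_{j-1}\oplus\mu'$, each unit of $A_j$ has degree $1$ and each unit of $R_{j-1}$ has degree $0$ or $2$. So the component of each $r\in A_j$ is an alternating path $P_r$ that ends at a supply unit unmatched in $\mu_{j-1}$. Let $E$ be the union of the other components. Then $\mu_{j-1}\oplus E$ matches exactly $R_{j-1}$, and hence
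\[
c_\theta(\mu')-c_\theta(\mu_j)=c_\theta(\mu_{j-1}\oplus E)-c_\theta(\mu_{j-1})\ge0 .
\]
Thus $\mu_j$ is $\theta$-optimal. The two bounds follow from \eqref{eq:sandwich}, by comparing $\mu_j$ with the restriction to $R_j$ of a matching of length $\OPT$.
\end{proof}

Starting from $\mu_0=\emptyset$ and breaking ties by a fixed rule, we obtain matchings $\mu_1,\mu_2,\dots$. Let $F_j$ be the set of supply units unmatched in $\mu_j$. The map $r\mapsto s(r)$ is a bijection from $A_j$ to $B_j\triangleq F_{j-1}\setminus F_j$. Define
\[
w_j\triangleq\sum_{r\in A_j}|s(r)-r| .
\]
In the batched model our algorithm matches each $r\in A_j$ to $s(r)$, and so pays $w_j$ in period $j$.

In the random-order model we form the batches ourselves. Let $k_j\triangleq\lfloor n/2^j\rfloor$. \emph{Epoch} $j\ge1$ consists of the periods $n-k_{j-1}+1,\dots,n-k_j$, and $A_j$ is the set of demand units that arrive in it. The units $s(r)$ are known only once the epoch is over. During the epoch we therefore run greedy on a set $V$ of \emph{virtually free} supply units, and afterwards we reset $V$ to $F_j$. A bijection $\pi$ from $V$ to the supply units that are really unused converts virtual matches into real ones.

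\begin{algorithm}[ht]
\caption{Tilted Greedy}
\label{alg:TG}
\begin{algorithmic}[1]
\State Draw $\theta$. Set $V\gets S$ and $\pi\gets$ identity.
\For{each epoch $j=1,2,\dots$}
  \For{each $r\in A_j$, as it arrives}
    \State $g(r)\gets$ a unit of $V$ nearest to $r$
    \State Match $r$ to $\pi(g(r))$, and remove $g(r)$ from $V$
  \EndFor
  \State Compute $\mu_j$ and $(s(r))_{r\in A_j}$ as in Lemma~\ref{lem:nested}
  \State Set $V\gets F_j$, and update $\pi$ as in Lemma~\ref{lem:reset}
\EndFor
\end{algorithmic}
\end{algorithm}

The algorithm solves $O(\log n)$ assignment problems and does not depend on $K$. Let $\gamma_j\triangleq\sum_{r\in A_j}|g(r)-r|$ be the virtual cost of epoch $j$.

\begin{lemma}[Real cost versus virtual cost]
\label{lem:reset}
The bijection $\pi$ can be updated in line 8 so that, for every $J$, the real cost of the first $J$ epochs is at most $\sum_{j\le J}(2\gamma_j+w_j)$.
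\end{lemma}

\begin{proof}
Let $G_j\triangleq g(A_j)$. Line 8 changes $V$ from $F_{j-1}\setminus G_j$ to $F_{j-1}\setminus B_j$. That is, it inserts $G_j\setminus B_j$ and removes $B_j\setminus G_j$. The map $\tau:g(r)\mapsto s(r)$ is a bijection from $G_j$ to $B_j$ of total length at most $\gamma_j+w_j$.

Starting from $x\in G_j\setminus B_j$, apply $\tau$ repeatedly until reaching a unit $\tau^*(x)\in B_j\setminus G_j$. Since $\tau$ is injective and $x$ is not in its image, these chains terminate and are disjoint. So $\tau^*$ is a bijection from $G_j\setminus B_j$ to $B_j\setminus G_j$, and by the triangle inequality its total length is at most $\gamma_j+w_j$. Set $\pi(x)\gets\pi(\tau^*(x))$ for $x\in G_j\setminus B_j$.

Consider the potential $\Phi\triangleq\sum_{x\in V}|x-\pi(x)|$, which starts at $0$ and is never negative. The update above raises $\Phi$ by at most $\gamma_j+w_j$. The real match in line 5 costs at most $|r-g(r)|+|g(r)-\pi(g(r))|$, and lowers $\Phi$ by the second term. Summing over all steps proves the claim.
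\end{proof}

\subsection{Batched model: Proof of Theorem~\ref{thm:batch}}
\label{subsec:batch}

\subsubsection{Intuition: Long paths that are nearly free}

This paragraph is informal. Augmenting along $P_r$ raises the optimal tilted cost by some amount $e_r\ge0$, while the algorithm pays $|s(r)-r|$. The $e_r$ sum to $O(\OPT)$ over all batches. So paths with $e_r\ge\delta|s(r)-r|$ cost $O(\OPT/\delta)$ in total. Each remaining path is a near tie, and changing $\theta$ by about $\delta$ would make it profitable. Near ties therefore create curvature in the optimal tilted cost, viewed as a function of $\theta$. This function is concave and $O(\OPT)$-Lipschitz, so it has little curvature at a random $\theta$. As a result, near ties cost $O(\delta\,\OPT)$ per batch. The choice $\delta=1/\sqrt J$ balances the two terms.

\subsubsection{Formal proof}

Fix the instance. In the next lemma $\theta$ and $z$ are independent and have the \emph{unconditioned} law $N(0,\sigma^2\mathrm{Id})$. Let $\mathcal E\triangleq\{|\theta|\le1/2\}$. The matchings $\mu_j$ and the costs $w_j$ are functions of $\theta$, defined on $\mathcal E$.

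\begin{lemma}[Cost of one batch]
\label{lem:onebatch}
For every $j\ge1$ and $\delta>0$,
\[
\frac{\delta\sigma}{\sqrt{2\pi}}\,\Ex[w_j\mathbf 1_{\mathcal E}]\le\frac12\,\Ex\big[\big(c_\theta(\mu_j)-c_\theta(\mu_{j-1})\big)\mathbf 1_{\mathcal E}\big]+\frac34\,\delta^2\,\OPT .
\]
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of matchings of length at most $6\,\OPT$ that match every unit of $R_{j-1}$, and possibly other demand units as well. This set is finite and nonempty, and it does not depend on $\theta$. Define
\[
U(y)\triangleq\min_{\mu\in\mathcal M}c_y(\mu),\qquad y\in\bR^d .
\]
Each $c_y(\mu)$ is affine in $y$, with gradient of norm at most $\len(\mu)$. Hence $U$ is concave and $6\,\OPT$-Lipschitz. Let
\[
\Delta(\theta)\triangleq U(\theta)-\Ex_z\,U(\theta+\delta z).
\]
By Jensen's inequality, $\Delta(\theta)\ge0$ for every $\theta$.

We first bound $\Ex\Delta$ from above. The vector $\theta+\delta z$ has the law of $\sqrt{1+\delta^2}\,\theta$, and $\Ex|\theta|\le\sigma\sqrt d=1/4$. Therefore
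\begin{equation}
\label{eq:Delta-upper}
\Ex\,\Delta(\theta)=\Ex\big[U(\theta)-U(\sqrt{1+\delta^2}\,\theta)\big]\le6\,\OPT\cdot\frac{\delta^2}{2}\cdot\frac14=\frac34\,\delta^2\,\OPT .
\end{equation}

Next we bound $\Delta(\theta)$ from below for a fixed $\theta$ with $|\theta|\le1/2$. Every edge has nonnegative tilted cost. So any matching that covers $R_{j-1}$ has tilted cost at least $c_\theta(\mu_{j-1})$, and in particular
\begin{equation}
\label{eq:U-lower}
U(\theta)\ge c_\theta(\mu_{j-1}).
\end{equation}
For $r\in A_j$ put
\[
e_r\triangleq c_\theta(\mu_{j-1}\oplus P_r)-c_\theta(\mu_{j-1})\ge0,\qquad v_r\triangleq s(r)-r .
\]
The paths are disjoint, so $\sum_{r\in A_j}e_r=c_\theta(\mu_j)-c_\theta(\mu_{j-1})$. Augmenting along $P_r$ adds $r$ and $s(r)$ to the set of matched units and leaves the rest of that set unchanged. It therefore changes $c_{\theta+\delta z}$ by exactly $e_r+\delta\,z\cdot v_r$.

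Given $z$, augment $\mu_{j-1}$ along those paths for which $z\cdot v_r<0$. The resulting matching is contained in $\mu_{j-1}\cup\mu_j$, so it belongs to $\mathcal M$ by Lemma~\ref{lem:nested}. Hence
\[
U(\theta+\delta z)\le c_{\theta+\delta z}(\mu_{j-1})+\sum_{r\in A_j}(e_r+\delta\,z\cdot v_r)\,\mathbf 1\{z\cdot v_r<0\}.
\]
Now average over $z$. The first term has mean $c_\theta(\mu_{j-1})$. Also $\Pr(z\cdot v_r<0)\le1/2$, and $\Ex[(z\cdot v_r)\mathbf 1\{z\cdot v_r<0\}]=-\sigma|v_r|/\sqrt{2\pi}$. Together with \eqref{eq:U-lower} this gives
\[
\Delta(\theta)\ge\frac{\delta\sigma}{\sqrt{2\pi}}\,w_j-\frac12\big(c_\theta(\mu_j)-c_\theta(\mu_{j-1})\big)\qquad\text{on }\mathcal E .
\]
Since $\Delta\ge0$ off $\mathcal E$, the lemma follows from \eqref{eq:Delta-upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
Sum Lemma~\ref{lem:onebatch} over $j=1,\dots,J$, with $\delta=1/\sqrt J$. The first terms on the right telescope, and $c_\theta(\mu_J)\le\frac32\OPT$. So the right-hand sides add up to at most $\frac32\OPT$. With $\sigma=1/(4\sqrt d)$ we obtain
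\[
\Ex\Big[\mathbf 1_{\mathcal E}\sum_{j\le J}w_j\Big]\le6\sqrt{2\pi dJ}\cdot\OPT .
\]
Since $\Ex|\theta|^2=1/16$, Markov's inequality gives $\Pr(\mathcal E)\ge3/4$. The algorithm's tilt is conditioned on $\mathcal E$, so its expected cost satisfies
\begin{equation}
\label{eq:batch-bound}
\sum_{j\le J}\Ex\,w_j\le8\sqrt{2\pi dJ}\cdot\OPT .\qedhere
\end{equation}
\end{proof}

\subsection{Random-order model: Proof of Theorem~\ref{thm:upper}}
\label{subsec:random}

Greedy does badly in random order if it has to serve all the demand. It does well if it has to serve only a fixed fraction. We therefore compare its cost in one epoch with a matching of the demand of two consecutive epochs. This is the only step that uses the random order.

\begin{lemma}[Cost of greedy in one epoch]
\label{lem:greedy}
For every $j\ge1$, we have $\Ex\,\gamma_j\le2\,\Ex[w_j+w_{j+1}]$.
\end{lemma}

\begin{proof}
Let $a\triangleq|A_j|$ and $a'\triangleq|A_{j+1}|$. Since $a=\lceil k_{j-1}/2\rceil\le k_j+1$ and $a'=\lceil k_j/2\rceil$, we have $a\le2a'+1$.

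Condition on $\theta$, on the arrivals before epoch $j$, and on the unordered set $T\triangleq A_j\cup A_{j+1}$. This fixes $F_{j-1}$, and the units of $T$ still arrive in uniformly random order. Let $W$ be the least length of a matching of $T$ into $F_{j-1}$. The conditioning fixes $W$ too. The map $r\mapsto s(r)$ is one such matching, so $W\le w_j+w_{j+1}$ for every order of $T$.

For $a'<i\le a+a'$, consider the moment in epoch $j$ at which $i$ units of $T$ have yet to arrive. Let $W_i$ be the least length of a matching $\nu$ of those units into the current set $V$, so that $W_{a+a'}=W$. The next arrival $r$ is uniform among the $i$ units, and $|g(r)-r|\le|\nu(r)-r|$. So, given the past, this step has expected virtual cost at most $W_i/i$.

Suppose this is not the last step of the epoch. Remove $r$ from $\nu$. If $g(r)=\nu(r')$ for some $r'\ne r$, rematch $r'$ to $\nu(r)$. Since
\[
|r'-\nu(r)|\le|r'-\nu(r')|+|g(r)-r|+|r-\nu(r)|,
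\]
we get $W_{i-1}\le W_i+|g(r)-r|$ in all cases. Thus $\Ex W_{i-1}\le(1+1/i)\,\Ex W_i$, and by induction $\Ex W_i\le W(a+a'+1)/(i+1)$. The conditional expectation of $\gamma_j$ is therefore at most
\[
\sum_{i=a'+1}^{a+a'}\frac{W(a+a'+1)}{i(i+1)}=\frac{a}{a'+1}\,W\le2W .
\]
Removing the conditioning completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $J\triangleq\lfloor\log_2(n/(K+1))\rfloor+1$. Then $k_J\le K$, so the first $n-K$ arrivals fall in the first $J$ epochs. Also $J+1\le\lambda$. By Lemmas~\ref{lem:reset} and~\ref{lem:greedy}, the expected cost of these arrivals is at most
\[
\sum_{j\le J}\Ex[2\gamma_j+w_j]\le9\sum_{j\le J+1}\Ex\,w_j .
\]
The tilt is independent of the arrival order, and \eqref{eq:batch-bound} holds for each fixed order. So the right-hand side is at most $72\sqrt{2\pi d\lambda}\cdot\OPT\le181\sqrt{d\lambda}\cdot\OPT$.
\end{proof}

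\section{Discussion}
\label{sec:discussion}

The hierarchical urn is exchangeable, and its law may be revealed to the algorithm. Theorem~\ref{thm:lower} thus shows that the constant ratios for i.i.d.\ demand do not extend to exchangeable demand with a known law, even on the line. The proof bounds only the distance from each arrival to the nearest unused supply unit. So the lower bound persists if the platform may relocate its unused supply for free before every period.

\subsection{Related work}

Online metric matching was introduced in \cite{KP93,KMV94}. Raghvendra \cite{Rag16} settled the random-order model for general metrics with a deterministic algorithm. Our algorithm is randomized and uses the geometry of $\bR^d$. Gairing and Klimm \cite{GK19} showed that in random order greedy is $n$-competitive, and that its ratio is polynomial in $n$ even on the line. Lemma~\ref{lem:greedy} is an argument of the same kind as their upper bound, stopped early. The survey of earlier work in \cite{YY26} gives a recent account of the area. For a non-bipartite variant in which all agents arrive online, the random-order ratio on the line is unbounded \cite{ABCG26}. That is a different problem from ours.

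The lower bound shares with Kanoria \cite{Kan25} the dyadic tree with additive slack, the top-down routing by counts, and the view that each stage of the horizon has its own length scale. That paper studies uniform i.i.d.\ locations and bounds expected distances. It does not consider adversarial locations or competitive ratios. From Peserico and Scquizzato \cite{PS23} we take the overall comparison between an online cost of $n$ per scale and an offline cost of $n\sqrt{\log n}$.\footnote{An $\Omega(\log n)$ bound for adversarial order was announced in \cite{Wan21}. Later papers such as \cite{YY26} continue to give Fact~\ref{fact:PS} as the known lower bound, and we do not use \cite{Wan21}.} Cancellation between scales of this kind goes back to Ajtai, Koml\'os and Tusn\'ady \cite{AKT84}. What is new here is an exchangeable process that keeps both features. It can be seen as a P\'olya tree \cite{MSW92} in which drawn tickets are removed rather than reinforced. We were also guided by log-gases and by Chatterjee's hierarchical Coulomb gas \cite{Cha19}, in which the counts in intervals fluctuate very little.

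The upper bound builds on Permutation \cite{KP93,KMV94}. Adding one random linear term to an offline objective is the idea of follow-the-perturbed-leader \cite{KV05}. Simulating reassignments through virtual supply units is a standard device; see, for example, \cite{BBGN14}.

\subsection{Open directions}

We have not determined how the ratio depends on the dimension. The bound $O(\sqrt{d\log n})$ is tight for constant $d$. It is also tight when $d$ is a large enough constant times $\log n$, by the following standard example. Take $n+1$ points with pairwise distances in $[1,2]$, and put supply at $n$ of them. Put demand at the remaining point and at all supply sites but a uniformly random one, so that $\OPT\le2$. Suppose the demand at the remaining point has arrived and $k\ge2$ supply sites have not yet seen demand. Then one of these $k$ sites is already used, and the next arrival costs at least $1/k$ in expectation. Summing over $k\le n/2$ gives $\Omega(\log n)$. For intermediate $d$ we do not know whether the truth is closer to $\sqrt{d\log n}$ or to $d+\sqrt{\log n}$.

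The tilt relies on linear functions. It would be interesting to find a substitute for it in doubling metrics. It would also be interesting to know the limit of $\rho_1(n,0)/\sqrt{\log n}$, if there is one.

\appendix

\section{Proof of Theorem~\ref{thm:lower}}

Consider the hierarchical urn of Section~\ref{sec:random} with parameter $L=2^h\le n$, and let $r_1,\dots,r_n$ be the demand locations it generates. The urn of a cell $I$ holds $|I|+2$ tickets, and at most $|I|+1$ tickets name $I$. So no draw is ever made from an empty urn.

\begin{lemma}[The demand is in random order]
\label{lem:exch}
Given the multiset $\{r_1,\dots,r_n\}$, the sequence $(r_1,\dots,r_n)$ is a uniformly random ordering of it.
\end{lemma}

\begin{proof}
A sequence of locations determines the sequence of names drawn from each urn. Consider an urn that starts with $m_i$ tickets bearing name $i$. The probability that it yields a given sequence in which name $i$ occurs $n_i$ times is
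\[
\prod_i(m_i)_{n_i}\Big/\Big(\sum_i m_i\Big)_{\sum_i n_i},\qquad\text{where }(m)_q\triangleq m(m-1)\cdots(m-q+1).
\]
The probability of a sequence of locations is the product of these factors over all urns. Each $n_i$ is the number of demand units in the cell or point named $i$. So the product depends only on the multiset.
\end{proof}

Fix a time $0\le t\le n$. For a cell $I$, let $N_I$ be the number of $r_1,\dots,r_t$ that lie in $I$, and let $a_I$ be the number of undrawn tickets naming $I$. Thus $a_I=|I|-N_I$ for a block, and $a_I=|I|+1-N_I$ for any other cell. If $I$ has depth less than $h$, the number of tickets left in its own urn is
\begin{equation}
\label{eq:slack}
u_I\triangleq a_{I'}+a_{I''}=|I|+2-N_I\ge a_I+1 .
\end{equation}
Let $\cG_\ell$ be the $\sigma$-field generated by the counts $N_I$ of all cells of depth at most $\ell$.

\begin{lemma}[How a cell splits]
\label{lem:split}
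If $I$ has depth $\ell<h$, then
\[
\Ex[a_{I'}-a_{I''}\mid\cG_\ell]=0\qquad\text{and}\qquad\Ex[(a_{I'}-a_{I''})^2\mid\cG_\ell]\le u_I .
\]
\end{lemma}

\begin{proof}
We may shuffle all the urns independently in advance, and then draw the tickets of each urn in their shuffled order. The counts that generate $\cG_\ell$ depend only on the shuffles of the top urn and of the urns at depths less than $\ell$. So, given $\cG_\ell$, the tickets left in the urn of $I$ form a uniformly random subset of size $u_I$ of its initial contents. Give the value $+1$ to the tickets naming $I'$ and $-1$ to those naming $I''$. Then $a_{I'}-a_{I''}$ is a sum of $u_I$ values sampled without replacement from a population with mean zero. Each value has mean $0$ and variance $1$, and any two have covariance $-1/(|I|+1)<0$.
\end{proof}

\begin{lemma}[The offline cost is small]
\label{lem:opt}
We have $\Ex[\OPT]\le n\sqrt{h/2}$.
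\end{lemma}

\begin{proof}
Take $t=n$. The top urn is then empty, so $N_B=L$ and $u_B=2$ for each block $B$. By Lemma~\ref{lem:split}, a child $H$ of a cell $I$ has $\Ex\,a_H=\Ex\,u_I/2$, and $u_H=a_H+1$ if $H$ has an urn. By induction on the depth, $\Ex\,u_I=2$ for every cell $I$ of depth less than $h$.

Let $D(x)$ be the number of demand units in $\{1,\dots,x\}$, minus $x$. Matching demand to supply in sorted order costs $\sum_{x=1}^n|D(x)|$. If $x>bL$ then $D(x)=0$. Now fix $x\le bL$, write $[x]\triangleq\{1,\dots,x\}$, and define
\[
D_\ell\triangleq\sum_{H\text{ of depth }\ell}\Big(\frac{N_H}{|H|}-1\Big)\,\big|H\cap[x]\big| .
\]
Then $D_0=0$ and $D_h=D(x)$. Let $I$ be the cell of depth $\ell<h$ that contains $x$. Every other cell of that depth contributes the same amount to $D_\ell$ as its two children do to $D_{\ell+1}$. Hence
\[
D_{\ell+1}-D_\ell=(N_{I'}-N_{I''})\,\frac{|I'\cap[x]|-|I''\cap[x]|}{|I|}.
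\]
The fraction is deterministic and lies in $[0,1/2]$, and $N_{I'}-N_{I''}=a_{I''}-a_{I'}$. By Lemma~\ref{lem:split}, $(D_\ell)$ is a martingale for $(\cG_\ell)$ whose increments have second moment at most $\Ex\,u_I/4=1/2$. Therefore $\Ex|D(x)|\le\sqrt{h/2}$. Summing over $x$ proves the lemma.
\end{proof}

We now turn to the online cost. Fix $t<n$, and let $k\triangleq n-t$ be the number of arrivals still to come. For a cell $I$ let $p_I\triangleq\Pr(r_{t+1}\in I\mid r_1,\dots,r_t)$. By the definition of the process,
\begin{equation}
\label{eq:p}
p_B=\frac{a_B}{k}\ \text{ for a block }B,\qquad p_{I'}=p_I\,\frac{a_{I'}}{u_I},\qquad p_{I''}=p_I\,\frac{a_{I''}}{u_I}.
\end{equation}
In particular, $p_I$ is $\cG_\ell$-measurable if $I$ has depth $\ell$. Since $a_I\le u_I$, induction on the depth shows that
\begin{equation}
\label{eq:p-bound}
p_I\le a_I/k\qquad\text{for every cell }I .
\end{equation}
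We measure how well the next arrival can be predicted at depth $\ell$ by
\[
q_\ell\triangleq\Ex\sum_{I\text{ of depth }\ell}p_I^2 .
\]

\begin{lemma}[The next arrival is spread out]
\label{lem:spread}
For $0\le\ell\le h$ we have $q_\ell\le2^{-\ell}L/n+1/k$. For $0\le\ell<h$ we have $q_{\ell+1}\le\frac34q_\ell$.
\end{lemma}

\begin{proof}
For a block $B$, the count $a_B$ is hypergeometric with mean $kL/n$, and its variance is at most its mean. So $\Ex\,p_B^2\le(L/n)^2+L/(nk)$. There are at most $n/L$ blocks, which gives $q_0\le L/n+1/k$.

Let $I$ have depth $\ell<h$. By \eqref{eq:slack} and \eqref{eq:p},
\[
p_{I'}^2+p_{I''}^2=\frac{p_I^2}{2}\Big(1+\frac{(a_{I'}-a_{I''})^2}{u_I^2}\Big).
\]
Lemma~\ref{lem:split} then yields
\begin{equation}
\label{eq:recursion}
q_{\ell+1}\le\frac{q_\ell}{2}+\frac12\,\Ex\sum_{I\text{ of depth }\ell}\frac{p_I^2}{u_I}.
\end{equation}
We bound the last sum in two ways. First, \eqref{eq:slack} and \eqref{eq:p-bound} give $p_I/u_I\le1/k$, and the $p_I$ of a given depth sum to at most $1$. So $q_{\ell+1}\le q_\ell/2+1/(2k)$, and the first claim follows by induction. Second, if $p_I>0$ then $a_I\ge1$ by \eqref{eq:p-bound}, and hence $u_I\ge2$ by \eqref{eq:slack}. Using this in \eqref{eq:recursion} gives the second claim.
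\end{proof}

\begin{remark}
The second claim is where the slack is needed. Without the extra tickets, an urn could hold a single ticket, and the next arrival in its cell would be known exactly.
\end{remark}

\begin{lemma}[Cost of one period]
\label{lem:period}
If $n/L\le k\le2^{-16}n$, then every online algorithm pays at least $2^{-19}\,n/k$ in expectation in period $t+1=n-k+1$.
\end{lemma}

\begin{proof}
We have $2^{16}\le n/k\le L$. So there is a depth $\ell\le h-16$ whose cell size $2^{-\ell}L$ is the largest power of two not exceeding $n/k$. By Lemma~\ref{lem:spread}, $q_\ell\le2/k$, and hence
\[
q_{\ell+16}\le\Big(\frac34\Big)^{16}\frac2k\le\frac1{48k}.
\]
The cells of depth $\ell+16$ have size $m\triangleq2^{-\ell-16}L\ge2^{-17}n/k$.

The algorithm has $k$ unused supply units. They are determined by $r_1,\dots,r_t$ and by its own randomness, which is independent of the urns. Call a cell of depth $\ell+16$ \emph{covered} if it contains a point at distance less than $m$ from an unused supply unit. At most $3k$ cells are covered. By the Cauchy--Schwarz and Jensen inequalities,
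\[
\Pr(r_{t+1}\text{ lies in a covered cell})=\Ex\sum_{I\text{ covered}}p_I\le\sqrt{3k\,q_{\ell+16}}\le\frac14 .
\]
On the other hand, $r_{t+1}$ lies in some block with probability $bL/n\ge1/2$. So with probability at least $1/4$ it lies in a cell that is not covered, and then the match costs at least $m$. The expected cost is at least $m/4\ge2^{-19}n/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The line embeds isometrically in $\bR^d$, so it suffices to treat $d=1$. Let $h\triangleq\lfloor\log_2(n/(K+1))\rfloor$, so that $\lambda<h+3$.

Suppose first that $h\le33$. Put all the supply at $0$ and all the demand at $1$. This shows that $\rho_1(n,K)\ge(n-K)/n\ge1/2$, which exceeds $2^{-21}\sqrt\lambda$.

Now suppose that $h\ge34$, and use the hierarchical urn with $L=2^h$. Since $n/L\ge K+1$, every period covered by Lemma~\ref{lem:period} is among the first $n-K$. As $\lceil n/L\rceil\le2n/L$, the expected cost of the first $n-K$ matches of any algorithm is at least
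\[
2^{-19}\,n\sum_{n/L\le k\le2^{-16}n}\frac1k\;\ge\;2^{-19}\,n\,\ln\frac{2^{-16}n}{2n/L}\;=\;2^{-19}\,n\,(h-17)\ln2\;\ge\;2^{-20}\,nh\ln2 .
\]
Suppose that an algorithm guarantees the ratio $\rho$ in the random-order model. By Lemma~\ref{lem:exch}, its guarantee applies conditionally on the multiset of demand locations. So the same expected cost is at most $\rho\,\Ex[\OPT]$, which is at most $\rho\,n\sqrt{h/2}$ by Lemma~\ref{lem:opt}. Since $\lambda\le2h$, we conclude that
\[
\rho\ge2^{-20}\ln2\cdot\sqrt{2h}\ge2^{-21}\sqrt\lambda .\qedhere
\]
\end{proof}

\end{document}
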